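\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}

\title{Long term behaviour of a priority queueing network\\ with three stations is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\small
We consider multiclass queueing networks with static priorities, infinite buffers and positive service times. Gamarnik and Katz conjectured that no algorithm can decide whether such a network is stable. We prove this, both in their deterministic setting and for Poisson arrivals and exponential services. A single network with three stations suffices: its routes and priorities are fixed, and only the mean service times vary. In the unstable case the process goes to infinity along a thin strip adjoining a face of the orthant, and its motion along the strip carries out a computation which, with positive probability, the noise never corrupts.
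}
\end{abstract}

\section{Introduction}

The $M/M/1$ queue is a birth-and-death process on $\Z_+$ that counts the jobs at a single server. Its long term behaviour depends on one number, the load: the process is positive recurrent exactly when the load is less than $1$. The same test applies to one server shared by several classes of jobs and, station by station, to Jackson networks (e.g., see \cite{Bramson}). No such test is known when several stations each serve several classes.

This paper is concerned with the following model. There are finitely many single server \emph{stations} and finitely many \emph{routes}. A route is a finite sequence of \emph{classes}, and each class occurs once, on one route. A class $c$ is located at one station and has an infinite buffer and a mean service time $m_c>0$. Jobs enter every route at rate $1$, pass through its classes in order and leave. Each station ranks its classes once and for all, and serves the oldest job of the highest non-empty class. The priorities may be preemptive (with resumption) or non-preemptive. In the \emph{Markovian network} the arrivals are Poisson and the service times exponential, all independent. In the \emph{deterministic network} all interarrival and service times equal their means.

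The \emph{load} of a station is the sum of $m_c$ over its classes. Lu and Kumar \cite{LK} and Rybko and Stolyar \cite{RS} discovered that a network may be unstable although all loads are less than $1$, and a long search for the right criterion followed. Stability of an associated fluid model implies positive recurrence (\cite{RS}, \cite{Dai}). For two stations, Dai and Vande Vate \cite{DV} found explicit conditions for the fluid model to be stable under all non-idling policies at once. The monograph \cite{Bramson} surveys the subject.

Gamarnik \cite{Gam} showed that stability is undecidable for homogeneous random walks in $\Z_+^d$ and for queues under certain generalised priority rules. The work closest to ours is that of Gamarnik and Katz \cite{GK}, who proved undecidability for deterministic networks with non-preemptive static priorities. Their construction uses finite buffers and zero service times. They conjectured that the result remains true with infinite buffers and non-zero service times only. We prove this conjecture, and we also prove it in the presence of noise, with three stations and a fixed number of classes. We know of no earlier proof of either statement.

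The unstable case resembles the boundary effect found by Menshikov and Shcherbakov \cite{MS} (see also \cite{SV}). They showed that a pair of interacting birth-and-death processes can go to infinity inside a strip adjoining an axis. Their argument has two halves. Every trajectory is driven to the boundary; and, far from the origin, a trajectory is unlikely ever to leave the strip, because the disturbances decay as a power of the distance. Our proof has two similar halves, with a face of the orthant in place of the axis and with the process observed once per cycle of a Rybko--Stolyar oscillation. Their supermartingale is replaced here by a pathwise estimate. The new point is that the motion \emph{along} the strip is a piecewise linear map which can be programmed through the service times. The relative size of the noise is summable along an escaping trajectory, so the program can run for ever.

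The programming relies on known ideas. The coding of stacks by real numbers comes from \cite{Moore} and \cite{SS}. Machines that halt from every configuration are due to Hooper \cite{Hooper}, and they were used in \cite{BBKT} to prove that stability of saturated linear systems is undecidable.

\section{Results}

Let $Q_c(t)$ be the number of jobs in class $c$ at time $t$. The Markovian network is a continuous time Markov chain; in the non-preemptive case its state also records the classes in service. We consider it on the set of states accessible from the empty state, where it is irreducible.

For a vector $q=(q_c)$ let $L_c$ be the sum of $q_{c'}$ over $c$ and the classes before it on its route, and put $\|q\|=\max_c L_c$. A \emph{top set} consists of a class and all classes ranked above it at its station. We write $x^+=\max(x,0)$, and $|\cdot|$ is the maximum norm. Constants $C,C_0,C_1,\ldots$, and those implied by $O(\cdot)$, may depend on the network.

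Let $\delta\geq0$. Suppose that $T_c(t)$ are non-decreasing functions with $T_c(0)=0$, whose sum over the classes of any station is $1$-Lipschitz. Put $T_J=\sum_{c\in J}T_c$ and
\begin{equation}\label{q}
Z_c(t)=T_c(t)/m_c,\qquad q_c(t)=q_c(0)+Z_{c^-}(t)-Z_c(t),
\end{equation}
where $c^-$ is the class before $c$, and $Z_{c^-}(t)=t$ if $c$ begins a route. We call $q$ a \emph{$\delta$-solution} if $q_c(t)\geq-\delta$ for all $c$ and $t$, and if for every top set $J$
\begin{equation}\label{prio}
\max_{c\in J}q_c>\delta\ \text{ on }(t,t')\quad\Longrightarrow\quad T_J(t')-T_J(t)\geq t'-t-\delta .
\end{equation}
The $0$-solutions are the usual \emph{fluid solutions}. The fluid model is \emph{stable} if there is $H$ such that every fluid solution vanishes for $t\geq H\|q(0)\|$.

Fix a Turing machine $U$ for which it is undecidable whether $U$ halts on a given input word $w$.

\begin{theorem}\label{T1}
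There exist a network with three stations and fixed classes, routes and priorities, and an algorithm that assigns to each word $w$ positive rational means $m_c$, with all loads less than $0.51$, such that the following holds for both preemptive and non-preemptive service.
\begin{itemize}
\item[1)] If $U$ halts on $w$, then the fluid model is stable and the Markovian network is positive recurrent.
\item[2)] If $U$ does not halt on $w$, then the fluid model is not stable and the Markovian network is transient.
\end{itemize}
\end{theorem}

\begin{rem}
{\rm The difficulty does not come from a borderline between null and positive recurrence. In Part 2) we show that $\liminf_{t\to\infty}\|Q(t)\|/t>0$ with positive probability.}
\end{rem}

The next theorem gives the conjecture of \cite{GK} in its original setting.

\begin{theorem}\label{T2}
Consider the deterministic network with the same classes, routes, priorities and means, preemptive or not.
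\begin{itemize}
\item[1)] If $U$ halts on $w$, then $\sup_t\|Q(t)\|<\infty$ for every initial state.
\item[2)] One can compute from $w$ an initial state such that $\|Q(t)\|\to\infty$ if $U$ does not halt on $w$.
\end{itemize}
\end{theorem}

\begin{corollary}
For priority networks with three stations, infinite buffers and positive rational mean service times, each of the following properties is undecidable: positive recurrence, recurrence, stability of the fluid model, and boundedness of the deterministic network, whether from a given initial state or from all of them.
\end{corollary}

\begin{rem}
{\rm With one station, positive recurrence is decided by the load. The case of two stations remains open. We make no attempt to minimise the number of classes.}
\end{rem}

\section{Proofs}

\subsection{Construction of the network}

Fix the constants
$$K=10^5,\quad \gamma=10^{-7},\quad \nu=10^{-16},\quad \mu=\frac{1-26\nu}{1+34\nu},\quad \rho=\frac{\mu}{1+\mu}\in(0.45,\,0.5).$$
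Given $N>0$ write $N_k=(1+\nu)^kN$. For $\xi=(s,e)\in\R\times\R^n$ define
$$\sigma(\xi)=(1+7\nu)s-32\nu e_1-\frac{\nu}{n}\sum_{j=1}^ne_j,\qquad \K=\{(s,e):0\leq e_j\leq s\text{ for all }j\}.$$
The first lemma supplies the map that the network will iterate. It is proved in Section~\ref{PL1}.

\begin{lemma}\label{L1}
There exist $n$ and an algorithm that computes from $w$ rational linear forms $\ell_1,\ldots,\ell_n$ on $\R^{1+n}$, satisfying $\ell_i\leq s/2$ on $\K$, and a rational point $\xi^*\in\K$, such that the map $\Theta=(\sigma,\ell_1^+,\ldots,\ell_n^+)$ of $\K$ into itself has the following properties.
\begin{itemize}
\item[1)] If $U$ halts on $w$, then there is $C$ such that the first coordinate of $\Theta^k(s,e)$ is at most $C(1-\nu)^ks$ for all $(s,e)\in\K$ and $k\geq0$.
\item[2)] If $U$ does not halt on $w$, then for any $C$ and all sufficiently large $N$, every finite sequence $\xi_k\in\K$ with $\xi_0=N\xi^*$ and $|\xi_{k+1}-\Theta(\xi_k)|\leq CN_k^{2/3}$ has first coordinates $s_k\in[8N_k,40N_k]$.
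\end{itemize}
\end{lemma}

The network has the $n+3$ routes
\begin{align*}
&A_1\to A_2\to G_0\to D_{00}\to D_{01}\to\cdots\to D_{0n},\qquad B_1\to B_2,\qquad E_1\to E_2,\\
&S_j\to F_j\to R_j\to G_j\to D_{j0}\to D_{j1}\to\cdots\to D_{jn},\qquad j=1,\ldots,n.
\end{align*}
Let $D_i$ denote the block of classes $D_{0i},\ldots,D_{ni}$, in any fixed order. The locations and ranks are as follows, highest first.
\begin{align*}
\text{Station 1:}&\quad A_2,\ E_1,\ D_0,\ S_1,\ D_1,\ S_2,\ D_2,\ \ldots,\ S_n,\ D_n,\ B_1.\\
\text{Station 2:}&\quad B_2,\ A_1,\ F_n,\ R_n,\ F_{n-1},\ R_{n-1},\ \ldots,\ F_1,\ R_1.\\
\text{Station 3:}&\quad E_2,\ G_0,\ G_1,\ \ldots,\ G_n.
\end{align*}
All classes other than $A_1$, $F_j$ and $R_j$ are called \emph{transversal}. The face of interest is the set of states where the transversal classes are empty. To any state $q$ we attach coordinates $x=(x_0,\ldots,x_n)$ and $\xi(q)=(s,e)$ by
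\begin{equation}\label{coord}
x_0=2q_{A_1}=2\mu s,\qquad x_j=q_{F_j}+q_{R_j}=(1+\mu)s-e_j,\quad j\geq1 .
\end{equation}
Linear forms in $\xi$ are thus also linear forms in $x$. The choice of $\mu$ gives
\begin{equation}\label{sigma}
\sigma=\frac{1+\nu}{2}\,x_0+32\nu x_1+\frac{\nu}{n}\sum_{j=1}^nx_j .
\end{equation}

We now choose the means. Put $m_{A_2}=1/2$, $m_{B_2}=\rho$, $m_{E_2}=\gamma$ and $m_{F_j}=f$, where $f=\nu/(2n)$. The classes $A_1,B_1,E_1,S_j,R_j,G_j$ all have a small mean $h$. Put $\beta_i=\frac12-(i+1)h$, and define linear forms $\tau_n,\ldots,\tau_0$ and $g_0,\ldots,g_n$ by
\begin{gather}
\tau_n=\sigma,\qquad (1-h)(\tau_i-\tau_{i-1})=f\tau_i+h\ell_i,\label{tau}\\
\beta_i\tau_i=x_0/4+g_0+\cdots+g_i.\label{g}
\end{gather}
The mean of $D_{ji}$ is the coefficient of $x_j$ in $g_i$. As $h\to0$,
$$g_0\to\tfrac12(1-f)^n\sigma-x_0/4,\qquad g_i\to\tfrac12f(1-f)^{n-i}\sigma\quad(i\geq1).$$
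These limits have positive coefficients, by (\ref{sigma}) and since $(1-f)^n(1+\nu)>1$. So a search over $h=2^{-k}$ finds a value for which all means are positive and $(3n+4)h\leq\nu/2$. By (\ref{g}) with $i=n$, the means of the classes $D_{ji}$ sum to less than $17\nu$. Hence
\begin{equation}\label{small}
\sum_{c\neq A_2,B_2,E_2}m_c<18\nu ,
\end{equation}
and all loads are less than $0.51$.

Informally, a cycle runs as follows. First $A_2$ occupies station 1, and the amounts $x_j$ collect in the block $D_0$. Then $E_2$ closes station 3, while station 1 works down its list and finishes $D_i$ at time $\tau_i$. Between $\tau_{i-1}$ and $\tau_i$ station 2 works on the $i$th route, and by (\ref{tau}) an amount $\ell_i^+$ gets through $R_i$. Finally $B_2$ occupies station 2, while the other two stations empty.

\subsection{Proof of Theorem~\ref{T1}}

The proof rests on two more lemmas, proved in Sections~\ref{PL2} and~\ref{PL3}. The first says that a fluid solution which does not shrink reaches the face.

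\begin{lemma}\label{L2}
For any fluid solution with $\|q(0)\|=1$ there is a time $t\leq40$ at which either $\|q\|\leq1/2$, or all transversal classes are empty, $q_{A_1}>0$ and $x_j\leq Kq_{A_1}$ for all $j$.
\end{lemma}

The second describes one cycle started in a strip along the face.

\begin{lemma}\label{L3}
There exist $c_0,C_0>0$ with the following property. Let $q$ be a $\delta$-solution on $[0,3a]$ with $q(0)\geq0$ and $q_{A_1}(0)=a>0$. Suppose that initially $x_j\leq Ka$ for all $j$, and $q_c\leq\Delta$ for all transversal $c$, where $\delta\leq\Delta\leq c_0a$. Put $\xi=\xi(q(0))$. Then there exist $t'\in[a,3a]$ and $\xi'\in\K$, with first coordinate $\sigma(\xi)$, such that
\begin{itemize}
\item[1)] $|q_c(t')|\leq C_0\delta$ for all transversal $c$;
\item[2)] $|\xi(q(t'))-\xi'|\leq C_0\Delta$;
\item[3)] $\|q(t)\|\geq a/20$ for $t\leq t'$.
\end{itemize}
If $\ell_i(\xi)\leq a$ for all $i$, then one can take $\xi'=\Theta(\xi)$.
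\end{lemma}

It is essential that the bound in 1) does not involve $\Delta$. The width of the strip is set afresh in each cycle by the current noise.

We next relate trajectories to $\delta$-solutions. Take independent unit rate Poisson processes $\Pi$, one for each route and one for each class. The process of a route counts its arrivals. Class $c$ has completed $\Pi_c(u/m_c)$ jobs when it has been served for time $u$. Let
$$\Omega_N=\{|\Pi(u)-u|\leq(N+u)^{2/3}\text{ for all }u\geq0\text{ and all the processes }\Pi\}.$$
By the law of the iterated logarithm, $\P(\Omega_N)\to1$ as $N\to\infty$.

\begin{prop}\label{P1}
There is $C$ such that the following holds on $\Omega_N$, $N\geq1$, for all $t_0,H\geq0$. If $q(0)=Q(t_0)$ and $T_c(t)$ is the time spent on class $c$ during $[t_0,t_0+t]$, then $q$ is a $\delta$-solution on $[0,H]$ and $|Q(t_0+t)-q(t)|\leq\delta$ there, where $\delta=C(N+t_0+H)^{2/3}$.
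\end{prop}
{\it Proof of Proposition~\ref{P1}.}
Up to time $t_0+H$ the processes $\Pi$ are evaluated at arguments at most $u=(t_0+H)/\min_cm_c$. Put $b=(N+u)^{2/3}$. Then $|Q(t_0+t)-q(t)|\leq4b$. So $q_c\geq-4b$, and class $c$ is non-empty whenever $q_c>5b$. While a top set is non-empty, its station serves it, except possibly for the remainder of one non-preemptive service. The corresponding process $\Pi_c$ is constant during that remainder, which therefore lasts at most $2b$. Thus any $\delta\geq5b$ will do. Proposition~\ref{P1} is proved.

\paragraph{{\it Proof of Part 1) of Theorem~\ref{T1}.}}
Take a fluid solution with $\|q(0)\|=1$, and suppose that the second alternative of Lemma~\ref{L2} occurs. By Lemma~\ref{L3} with $\delta=\Delta=0$, within a bounded time the solution is on the face with $\xi(q)=(s,e)\in\K$ and $s$ bounded. At such a state $a=\mu s$, $x_j\leq2s\leq Ka$, $\ell_i\leq s/2\leq a$ and $\|q\|\leq2s$. Hence each further cycle applies the map $\Theta$ and lasts at most $3s$. By Part 1) of Lemma~\ref{L1} there is $H$, the same for all solutions, such that $\|q(t)\|\leq1/2$ for some $t\leq H/2$.

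By scaling and iteration, every fluid solution hits $0$ by time $H\|q(0)\|$. It then stays there. Indeed, otherwise it would vanish at some $t_1$ and nowhere in some $(t_1,t_2]$, and restarting it just after $t_1$ would give a zero before $t_2$. So the fluid model is stable.

The rest is the argument of \cite{RS} and \cite{Dai}. The $\delta$-solutions are uniformly Lipschitz, and their uniform limits as $\delta\to0$ are fluid solutions. By the Arzel\`a--Ascoli theorem, if $\delta$ is small enough, then every $\delta$-solution with $q(0)\geq0$ and $\|q(0)\|=1$ has $\|q(H)\|\leq1/4$. Rescaling and using Proposition~\ref{P1}, we get for large $N$
\begin{equation}\label{third}
\|Q(0)\|=N\quad\Longrightarrow\quad\|Q(HN)\|\leq N/3\ \text{ on }\Omega_N .
\end{equation}
In any case $\|Q(HN)\|$ is at most $N$ plus the number of arrivals, which has second moment $O(N^2)$. Therefore $\E\|Q(HN)\|\leq N/2$ whenever $\|Q(0)\|=N\geq N^*$, for some $N^*$.

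Put $\kappa_0=0$ and $\kappa_{j+1}=\kappa_j+H\|Q(\kappa_j)\|$. Then $\|Q(\kappa_j)\|+\kappa_j/(2H)$ is a supermartingale until $\|Q(\kappa_j)\|<N^*$. So the finite set $\{\|Q\|<N^*\}$ is reached in finite mean time from every state. The chain is irreducible and has finitely many transitions from each state, so it is positive recurrent.

\paragraph{{\it Proof of Part 2) of Theorem~\ref{T1}.}}
Take a large $N$ for which $N\xi^*$ corresponds under (\ref{coord}) to an integer state $Q(0)$ with jobs only in $A_1,F_1,\ldots,F_n$. This state is accessible from the empty one, by arrivals and by service completions at station 1. We work on $\Omega_N$.

We construct times $t_k$ and points $\xi_k\in\K$, starting from $t_0=0$ and $\xi_0=N\xi^*$, such that
\begin{gather}
Q_c(t_k)\leq C_2N_k^{2/3}\ \text{ for transversal }c,\qquad |\xi(Q(t_k))-\xi_k|\leq C_3N_k^{2/3},\label{strip}\\
N_k\leq t_{k+1}-t_k\leq123N_k,\qquad|\xi_{k+1}-\Theta(\xi_k)|\leq C_4N_k^{2/3}.\label{pseudo}
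\end{gather}
The constants $C_1,\ldots,C_4$ are chosen below, in this order, and $N$ is chosen last.

Suppose that $t_j,\xi_j$ have been constructed for $j\leq k$. Part 2) of Lemma~\ref{L1} gives $8N_k\leq s_k\leq40N_k$. By (\ref{strip}), the state $Q(t_k)$ then has $a=Q_{A_1}(t_k)\in[7N_k,41N_k]$, $x_j\leq Ka$ and $\ell_i\leq a$. Also $t_k+3a\leq123N_{k+1}/\nu$. So Proposition~\ref{P1} applies on $[t_k,t_k+3a]$ with $\delta=C_1N_k^{2/3}$, where $C_1$ depends only on the network.

Apply Lemma~\ref{L3} with $\Delta=C_2N_k^{2/3}$, where $C_2=(C_0+1)C_1$, and put
$$t_{k+1}=t_k+t',\qquad \xi_{k+1}=\Theta(\xi(Q(t_k)))\in\K.$$
Part 1) of that lemma gives the first bound in (\ref{strip}) at step $k+1$. Part 2) gives the second, with $C_3$ determined by $C_0,C_1,C_2$. Finally, (\ref{pseudo}) holds with $C_4$ equal to $C_3$ times a Lipschitz constant of $\Theta$ on $\R^{1+n}$. This completes the induction.

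By Part 3) of Lemma~\ref{L3}, $\|Q(t)\|\geq N_k/4$ on $[t_k,t_{k+1}]$. Thus on $\Omega_N$ the network never empties and $\liminf\|Q(t)\|/t>0$. Since $\P(\Omega_N)>0$, the chain is transient.

Fluid solutions exist from every initial state, as limits of rescaled trajectories. The same induction shows that those started at $Q(0)$ tend to infinity. Theorem~\ref{T1} is proved.

\subsection{Proof of Theorem~\ref{T2}}

The deterministic network is driven by counting functions with $|\Pi(u)-u|\leq1$, and this remains so when it is restarted at any moment. So the inequalities defining $\Omega_N$ always hold, and Proposition~\ref{P1} applies.

If $U$ halts on $w$, then (\ref{third}) holds from every starting time. Since $\|Q(t+u)\|\leq\|Q(t)\|+u+1$, the trajectory is bounded.

If $U$ does not halt, then the proof of Part 2) of Theorem~\ref{T1} applies unchanged. That proof, and those of Lemma~\ref{L3} and Part 2) of Lemma~\ref{L1}, consist of explicit estimates whose constants are computable from $w$. So a sufficiently large $N$ can be computed. Theorem~\ref{T2} is proved.

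\subsection{Proof of Lemma~\ref{L1}}\label{PL1}

A \emph{stack machine} has $d$ stacks, each holding a finite or infinite word over an alphabet $\{1,\ldots,m\}$, $m\geq2$, with the top letter first. It has finitely many rules $(\alpha_1,\ldots,\alpha_d)\to(\alpha_1',\ldots,\alpha_d')$, made of finite words. A rule applies if each $\alpha_l$ is a prefix of stack $l$, and it replaces that prefix by $\alpha_l'$. At most one rule may apply to any configuration, and the machine halts if none does. We use the machine $\mathcal M_w$ of Proposition~\ref{P3} in the Appendix.

\paragraph{{\it Coding of stacks.}}
Let $\theta=1/(2m+1)$, and for a letter $b$ put $\phi_b(z)=\theta(z+2b-1)$. The intervals $\phi_b([0,1])$ are disjoint subsets of $[\theta,1-\theta]$. For $\alpha=b_1\ldots b_k$ let $\phi_\alpha=\phi_{b_1}\circ\cdots\circ\phi_{b_k}$. For a rule $r$ as above and $z\in\R^d$ define
$$\omega_r(z)=\min_l\min\{\phi_{\alpha_l}^{-1}(z_l),\,1-\phi_{\alpha_l}^{-1}(z_l)\},\qquad \Phi_{r,l}(z)=\phi_{\alpha_l'}(\phi_{\alpha_l}^{-1}(z_l)).$$
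The compact boxes $\B_r=\{\omega_r\geq0\}=\prod_l\phi_{\alpha_l}([0,1])$ are disjoint, because no two rules apply together. Let $\B$ be their union. Compute an integer $M$ such that $1+M\omega_r\leq0$ on $\B\setminus\B_r$ for each $r$, and put
$$\omega=\max_r\omega_r,\qquad \Phi_l=\max_r\min\{\Phi_{r,l},\,1+M\omega_r\},\qquad\Phi=(\Phi_1,\ldots,\Phi_d).$$
Then $\B=\{\omega\geq0\}$, and $\Phi_l=\Phi_{r,l}\in[0,1]$ on $\B_r$.

To $z_l\in[0,1]$ attach the longest, possibly infinite, word all of whose finite prefixes $\alpha$ satisfy $z_l\in\phi_\alpha([0,1])$. Rule $r$ applies to the resulting configuration exactly when $z\in\B_r$, and then the next configuration is the one attached to $\Phi(z)$. If $U$ halts on $w$, it follows that no orbit of $\Phi$ stays in $\B$ for ever. By compactness there is then $j_0$ such that no orbit has more than $j_0$ consecutive points in $\B$.

\paragraph{{\it The forms $\ell_i$.}}
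In the formulas for $\omega$ and $\Phi$, multiply the constant term of every affine function by a new variable $u$. This gives functions $\tilde\omega(u,z)$ and $\tilde\Phi(u,z)$, equal to $u\omega(z/u)$ and $u\Phi(z/u)$ when $u>0$. For $y=(v,u,z)\in\R^{d+2}$ put
\begin{gather*}
\psi(s,y)=\tfrac2\theta\min\{u,\ \tilde\omega(u,z),\ s/4-u,\ s/4-z_1,\ldots,s/4-z_d\},\\
\Psi(s,y)=\big(\min\{v,\psi(s,y)\},\ u,\ \tilde\Phi(u,z)\big).
\end{gather*}
Here $z/u$ codes the configuration, and $v$ is a flag that is lost when the computation fails.

Using $b=b^+-(-b)^+$ and $\max(b,b')=b'+(b-b')^+$, write $\Psi^+$ as a composition of $p-1$ maps, each of which is linear followed by the coordinatewise positive part. The number $p$ and the dimensions of these maps depend only on $d$ and on the number of rules, and so not on $w$.

Split the coordinates of $e$ into layers $e^{(0)},\ldots,e^{(p-1)}$, where $e^{(0)}=(e_1,\ldots,e_{d+2})$ and layer $j\geq1$ holds the output of the $j$th map. This determines $n$. Put $y=s/4-e^{(0)}$ coordinatewise. The forms $\ell_i$ of layer 1 are those of the first map, applied to $(s,y)$. The forms of layer $j\geq2$ are those of the $j$th map, applied to $e^{(j-1)}$.

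Multiply the forms of each of these layers by a small positive rational, so that in each form the absolute values of the coefficients of $s,e$ sum to at most $1/2$. The composition becomes $\zeta\Psi^+$ for some rational $\zeta>0$. As the forms of layer 0 take the coordinates of
$$\sigma/4-(1+\nu)^p\zeta^{-1}e^{(p-1)}.$$
On $\K$ we have $\ell_i\leq s/2\leq\sigma$ for all $i$, so $\Theta(\K)\subset\K$. Along an orbit of $\Theta$, with subscripts now denoting time, the construction gives
\begin{equation}\label{y}
y_{k+p}=\min\{s_{k+p}/4,\ (1+\nu)^p\Psi(s_k,y_k)^+\}
\end{equation}
coordinatewise. Since $e_1=s/4-v$, we also have
\begin{equation}\label{s}
(1-2\nu)s_k+32\nu v_k\leq s_{k+1}\leq(1-\nu)s_k+32\nu v_k .
\end{equation}

\paragraph{{\it Proof of Part 1).}}
Suppose that $v_{k+jp}>0$. Going backwards in (\ref{y}), we see that $v$ and $\psi$ are positive at the times $k,k+p,\ldots,k+(j-1)p$. At these times $u>0$ and $z/u\in\B$, and $u$ and all coordinates of $z$ are less than $s/4$. So the truncation in (\ref{y}) has not affected $u$ or $z$, and the $j$ points $z/u$ are consecutive points of an orbit of $\Phi$. Hence $j\leq j_0$.

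Thus $v_k\leq0$ for $k\geq(j_0+1)p$, and from then on $s_{k+1}\leq(1-\nu)s_k$ by (\ref{s}). Before then $s_{k+1}\leq(1+7\nu)s_k$. This proves Part 1).

\paragraph{{\it Proof of Part 2).}}
Let $\pi_{j,l}$ be the word on stack $l$ after $j$ steps of $\mathcal M_w$ from its initial configuration, and let $z^*_l=\phi_{\pi_{0,l}}(1/2)$. For $-p<k\leq0$ put $s_k=8N_k$ and $y_k=N_k(1,1,z^*)$. Define $N\xi^*$ to have first coordinate $s_0$ and layer 0 equal to $s_0/4-y_0$. Its layer $j\geq1$ is the result of applying the first $j$ rescaled maps to $(s_{-j},y_{-j})$. Then $\xi^*\in\K$ is rational and independent of $N$.

All maps involved are Lipschitz. So a sequence as in Part 2) satisfies (\ref{y}) for $k>-p$, and (\ref{s}) for $k\geq0$, with errors $O(N_k^{2/3})$. For $k>-p$ let $j=\lceil k/p\rceil$, and define $\chi_k\in\R^d$ by $z_{k,l}/u_k=\phi_{\pi_{j,l}}(\chi_{k,l})$. We show by induction that
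\begin{equation}\label{ind}
8N_k\leq s_k\leq40N_k,\qquad \frac{u_k}{N_k},\frac{v_k}{N_k}\in\Big[\frac78,\frac98\Big],\qquad\chi_k\in\Big[\frac14,\frac34\Big]^d .
\end{equation}
This is clear for $k\leq0$. If it holds at $k\geq0$, then by (\ref{s})
$$8+12\nu-O(N^{-1/3})\leq s_{k+1}/N_k\leq40+O(N^{-1/3}),$$
which gives the first claim at $k+1$.

Now suppose that (\ref{ind}) holds at all times before $k+p$. Then $z_k/u_k$ lies in the box of the rule that the machine uses after $j$ steps, and $\omega(z_k/u_k)\geq\theta$. Hence $\psi(s_k,y_k)\geq v_k$. As $s_{k+p}/4\geq2N_{k+p}$, there is no truncation in (\ref{y}). Also $\Phi_l(z_k/u_k)=\phi_{\pi_{j+1,l}}(\chi_{k,l})$. Consequently, from time $k$ to time $k+p$, the two ratios in (\ref{ind}) change by $O(N_k^{-1/3})$, and
$$|\chi_{k+p}-\chi_k|=O\big(\theta^{-H_{j+1}}N^{-1/3}(1+\nu)^{-jp/3}\big),$$
where $H_j$ is the greatest length of the words $\pi_{j,l}$. By Proposition~\ref{P3}, $H_j=O(\log^2(j+2))$. So all these changes sum over $j$ to $O(N^{-1/3})$, and (\ref{ind}) persists if $N$ is large. The lemma is proved.

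\subsection{Proof of Lemma~\ref{L2}}\label{PL2}

By (\ref{q}), $L_c(t)=L_c(0)+t-Z_c(t)$, so $L_c(t)-t$ is non-increasing. While a station is non-empty, the sum of $m_cL_c$ over its classes decreases at rate at least $0.4$. Put $P=\max(L_{A_2},L_{B_2})$ and $V=P+4\gamma\|q\|$. By (\ref{small}), from any moment the wait until a given station is empty is at most
\begin{equation}\label{wait}
\tfrac52\textstyle\sum m_cL_c\leq\min\{\tfrac54V,\ \tfrac32\|q\|\},
\end{equation}
the sum being over the classes of that station.

Starting at a time $t$, wait in turn for stations $1,2,1,3,1$ to be empty, and let $u$ be the final time. Each wait multiplies $V$ by at most $4$, so $u-t\leq500V(t)$. The stations visited by any route form a subsequence of $1,2,1,3,1$. So all fluid present at time $t$ has left by time $u$, that is, $\|q(u)\|\leq u-t$.

Put $\eta=1/2000$, and note that $\|q\|\leq40$ on $[0,39]$. If $P(t)<\eta$ for some $t\leq39$, then $V(t)\leq2\eta$ and the first alternative of the lemma holds. We may therefore assume that $P\geq\eta$ on $[0,39]$.

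Let $u_1\leq u_2\leq u_3\leq u_4$ be the successive first times at which station 2, class $A_2$, station 1 and class $B_2$ are empty. By (\ref{wait}), $u_4\leq(5/2)^4-1<39$. During $[u_1,u_2]$ station 1 serves only $A_2$, so station 2 stays empty and $L_{A_2}(u_2)=0$. The left side of (\ref{wait}) now gives $u_3-u_2\leq200\gamma<\eta$. Hence $L_{A_2}(u_3)<\eta$, and so $q_{B_2}(u_3)=L_{B_2}(u_3)\geq\eta$. It follows that $u_4-u_3\geq\rho\eta>400\gamma$.

During $[u_3,u_4]$ station 2 serves only $B_2$, so $A_2$ and $E_1$ stay empty. The only inflow to station 3 is then into $E_2$, at rate $1$. This station holds work at most $80\gamma$, so it empties within time $200\gamma$ and stays empty. After that station 1 has only external inflows, and the same applies to it. Thus all transversal classes are empty at time $u_4$. At that time $q_{A_1}=P\geq\eta$, and $x_j\leq40\leq Kq_{A_1}$ for $j\geq1$. The lemma is proved.

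\subsection{Proof of Lemma~\ref{L3}}\label{PL3}

By scaling we take $a=1$, so that $x_0=2$. The symbols $\approx$, $\lesssim$, $\gtrsim$ denote relations that hold up to $O(\Delta)$, and $c_0$ is taken sufficiently small. We repeatedly use Proposition~\ref{P2} of the Appendix, where the present work $W_J$ and the offered work $X_J=W_J+T_J$ of a top set $J$ are defined.

The coordinates $x_j$ and all linear forms are evaluated at the initial state, and $\tau=\tau_n=\sigma$. By (\ref{sigma}) and (\ref{g}),
\begin{equation}\label{order}
1<\tau_0<\cdots<\tau_n\leq1+\gamma/100,\qquad\beta_{i-1}(\tau_i-\tau_{i-1})=h\tau_i+g_i\geq h\tau_i .
\end{equation}
Let $J_i$ be the top set of station 1 that ends with the block $D_i$. Thus $J_n$ omits only $B_1$.

\paragraph{{\it Step 1: class $A_2$ takes over station 1.}}
Route $B_1\to B_2$ starts almost empty, so $T_{B_2}(t)\lesssim t/2$. If $q_{A_1}>\delta$ on $(0,t)$, then (\ref{prio}) gives $T_{A_1}(t)\gtrsim t/2$. Otherwise $Z_{A_1}(t)\gtrsim1$. Hence $Z_{A_1}(t)\gtrsim\min\{t/(2h),1\}$, and $X_{\{A_2\}}(t)\gtrsim t$ for $t\leq1/2$. Therefore $T_{A_2}(1/2)\approx1/2$.

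Let $t^*$ be the first time in $[1/2,\tau]$ at which $q_c\leq\delta$ for all $c\in J_n$, with $t^*=\tau$ if there is none. By (\ref{prio}), $Z_{B_1}\approx Z_{B_2}\approx0$ on $[0,t^*]$. Apply Proposition~\ref{P2} to $\{B_2,A_1\}$, $\{A_2\}$ and $\{A_2,E_1\}$ in turn. For $t\leq t^*$ we get
\begin{equation}\label{A}
Z_{A_1}\approx\min\Big\{\frac th,1+t\Big\},\quad T_{A_2}\approx\min\Big\{t,\frac{1+t}2\Big\},\quad Z_{E_1}\approx\min\Big\{\frac{(t-1)^+}{2h},t\Big\}.
\end{equation}
If $t^*\leq1$, then $q_{E_1}(t^*)\approx t^*\geq1/2$, which is impossible. So $t^*>1$.

\paragraph{{\it Step 2: the data reach station 1, and station 3 closes.}}
On $[0,1]$ every class of station 1 other than $A_2$ has $Z_c\approx0$. So the work offered to station 2 is, up to $O(\Delta)$, affine with slope $h$ and initial value at most $18\nu K$. This station is therefore empty up to $O(\Delta)$ on $[1/2,1]$, and $Z_{R_j}\approx x_j$ there. On that interval the work offered to station 3 is in the same sense affine, with slope $2h$ and initial value at most $18\nu K$. So station 3 is empty up to $O(\Delta)$ at time $1$. As $Z_{A_2}(1)\approx2=x_0$, we obtain at $t=1$
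\begin{equation}\label{G}
Z_{G_j}(t)\approx x_j,\qquad j=0,\ldots,n .
\end{equation}
By (\ref{order}) and (\ref{A}), $\gamma Z_{E_1}(t)\gtrsim t-1$ on $[1,t^*]$. Hence $T_{E_2}(t)\approx t-1$, and (\ref{G}) holds throughout $[1,t^*]$.

\paragraph{{\it Step 3: station 1 works down its list.}}
We have $X_{J_i}(t)\gtrsim t$ on $[0,1]$. By (\ref{A}), (\ref{G}) and (\ref{g}), on $[1,t^*]$
$$X_{J_i}(t)\approx\frac{1+t}2+(i+1)ht+g_0+\cdots+g_i=t+\beta_i(\tau_i-t).$$
Therefore $T_{J_i}(t)\approx t-\beta_i(t-\tau_i)^+$ and $W_{J_i}(t)\approx\beta_i(\tau_i-t)^+$. With $i=n$, the definition of $t^*$ gives $t^*\approx\tau$. All our functions are Lipschitz, so the relations obtained up to $t^*$ hold up to $\tau$.

Adding $S_i$ to $J_{i-1}$ adds $ht$ to the offered work. Subtracting the service times of these two top sets, we find
\begin{equation}\label{S}
Z_{S_i}(t)\approx\min\{t,\ \beta_{i-1}(t-\tau_{i-1})^+/h\},\qquad t\leq\tau .
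\end{equation}
In particular $Z_{S_i}(\tau_i)\approx\tau_i$, by (\ref{order}). Finally $Z_{E_1}(\tau)\approx\tau>1$, because $W_{J_n}(\tau)\approx0$. So the bound $\gamma Z_{E_1}(t)\gtrsim t-1$, and with it (\ref{G}), extends to $[1,1+\gamma]$.

\paragraph{{\it Step 4: station 2 evaluates the forms.}}
By Step 2 and (\ref{S}), the top set ending with $R_i$ is empty up to $O(\Delta)$ at time $\tau_{i-1}$. During $[\tau_{i-1},\tau_i]$ its only inflows are that into $A_1$, which takes the fraction $h$ of the time, and the concave inflow (\ref{S}). By (\ref{tau}), the time not spent on $A_1$ is $f\tau_i+h\ell_i$.

Apply Proposition~\ref{P2}, from time $\tau_{i-1}$, to the top sets ending with $F_i$ and with $R_i$. Up to $O(\Delta)$, the time spent in this interval on $F_i$, and on $F_i$ and $R_i$ together, is respectively
$$\min\{f\tau_i+h\ell_i,\ f\tau_i\}\qquad\text{and}\qquad\min\{f\tau_i+h\ell_i,\ (f+h)\tau_i\}.$$
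So $Z_{R_i}$ increases by $\min\{\ell_i^+,\tau_i\}+O(\Delta)$ in this interval.

In all cases $Z_{R_i}(\tau)\approx x_i+e_i'$ for some $e_i'\in[0,\tau]$, since $Z_{S_i}(\tau)\approx\tau$. Put $\xi'=(\tau,e')$. If $\ell_l\leq1$ for all $l$, then $\ell_l<\tau_l$, and $A_1,F_l,R_l$ use all of $[\tau_{l-1},\tau_l]$ up to $O(\Delta)$. Then $R_i$ gets only $O(\Delta)$ service during $[\tau_i,\tau]$, and we may take $e_i'=\ell_i^+$.

\paragraph{{\it Step 5: class $B_2$ takes over station 2.}}
At time $\tau$ we have $W_{J_n}\approx0$, $q_{A_1}\approx0$ and $q_{B_1}\approx\tau$. Let $t\leq3h\tau$, so that $\tau+t\leq1+\gamma$. By (\ref{G}), the set $J_n$ receives service $\lesssim(\frac12+(n+1)h)t\leq2t/3$ during $[\tau,\tau+t]$. The dichotomy of Step 1 gives
$$Z_{B_1}(\tau+t)\gtrsim\min\{t/(3h),\ \tau\},$$
and by monotonicity this holds for larger $t$ too. Hence $T_{B_2}(\tau+t)\approx t$ for $t\leq0.4$, and $q_{B_2}(\tau+t)\gtrsim\tau-t/\rho>0.1$ for $0.1\leq t\leq0.4$.

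Let $t'$ be the first time after $\tau+0.1$ at which $q_{B_2}\leq\delta$. Until then $T_{B_2}(t)\approx t-\tau$ by (\ref{prio}), and so $q_{B_2}(t)\lesssim t-(t-\tau)/\rho$. Thus $t'$ exists and $\tau+0.4<t'<3$. On $[\tau,t']$ the other classes of station 2 get $O(\Delta)$ service, so $q_{A_2}\approx0$ there.

\paragraph{{\it Step 6: return to the strip.}}
By (\ref{prio}), on $[\tau+0.1,t']$ the functions $Z_{A_1}$ and $Z_{R_j}$ are constant up to $O(\delta)$, and not merely up to $O(\Delta)$. Apply Proposition~\ref{P2} to $\{A_2,E_1\}$ from time $\tau+0.1$, to the whole of station 3 from time $\tau+0.2$, and to the whole of station 1 from time $\tau+0.3$.

In each case the initial work is at most $0.01$, by (\ref{small}) and since $q_{A_2}\approx0$. The inflows come from outside, from $A_1$ and the $R_j$, or from classes already treated. So the offered work is affine up to $O(\delta)$, with slope at most $0.01$. Hence within time $0.1$ the classes in question have $q_c=O(\delta)$, and they keep this until $t'$. Their outflows are then affine up to $O(\delta)$, as the next application requires. Together with $|q_{B_2}(t')|\leq\delta$, this proves 1).

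By 1), $t'\approx Z_{B_2}(t')\approx(t'-\tau)/\rho$, that is, $t'\approx(1+\mu)\tau$. Also $Z_{S_i}(t')\approx t'$. Therefore
$$q_{A_1}(t')\approx t'-\tau\approx\mu\tau,\qquad q_{F_i}(t')+q_{R_i}(t')=x_i+Z_{S_i}(t')-Z_{R_i}(t')\approx(1+\mu)\tau-e_i'.$$
In view of (\ref{coord}), this is 2). Finally, 3) holds because $L_{A_2}\gtrsim1/2$ on $[0,1/2]$, $L_{B_2}\gtrsim1/2$ on $[1/2,\tau+0.1]$, and $q_{A_1}\gtrsim0.1$ on $[\tau+0.1,t']$. The lemma is proved.

\section*{Appendix}

Two auxiliary facts were used above. Proposition~\ref{P2} is the classical one-dimensional reflection formula, with an error term. Proposition~\ref{P3} is a version of Hooper's theorem \cite{Hooper} with a bound on the space used. Its proof follows his idea of nested restarts, and uses Bennett's history tape \cite{Bennett}.

A \emph{visit} is a maximal run of consecutive classes of a route at one station. In our network ranks decrease along every visit. For a top set $J$ put
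$$W_J=\sum_{c\in J}m_c\sum_{c'}q_{c'},\qquad X_J=W_J+T_J,$$
where $c'$ runs over $c$ and the classes before it in its visit. Then $W_J$ is a combination of the $q_c$, $c\in J$, with positive coefficients. By (\ref{q}), $X_J(t)-X_J(0)$ is the sum over $c\in J$ of $m_c$ times the inflow, up to time $t$, into the visit containing $c$.

\begin{prop}\label{P2}
Consider a $\delta$-solution, a top set $J$ and $\Delta\geq\delta$. Suppose that $X_J(u)\geq u-O(\Delta)$ on $[0,t_0]$, which is automatic if $t_0=0$. Suppose also that $X_J=X+O(\Delta)$ on $[t_0,t_1]$ with $X$ concave. Then $T_J(t)=t+O(\Delta)$ on $[0,t_0]$, and on $[t_0,t_1]$
$$T_J(t)=\min\{t,X(t)\}+O(\Delta),\qquad W_J(t)=(X(t)-t)^++O(\Delta).$$
The same holds with time and service counted from any later moment.
\end{prop}
{\it Proof of Proposition~\ref{P2}.}
We have $T_J(t)\leq t$, and $T_J(t)\leq T_J(u)+t-u\leq X_J(u)+t-u+O(\delta)$ for $u\leq t$. Conversely, let $u\leq t$ be the last time at which $\max_{c\in J}q_c\leq\delta$. Then $W_J(u)=O(\delta)$, and (\ref{prio}) gives $T_J(t)\geq X_J(u)+t-u-O(\delta)$. If there is no such time, then $T_J(t)\geq t-\delta$. Thus
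$$T_J(t)=t+\min\Big\{0,\ \min_{u\leq t}\,(X_J(u)-u)\Big\}+O(\delta).$$
A concave function on $[t_0,t]$ is least at an endpoint, and the claims follow. A $\delta$-solution restarted at a later moment is again a $\delta$-solution. Proposition~\ref{P2} is proved.

\begin{prop}\label{P3}
One can compute from $w$ a stack machine $\mathcal M_w$ and a finite initial configuration with the following properties. The alphabet and the numbers of stacks and rules do not depend on $w$. If $U$ halts on $w$, then $\mathcal M_w$ halts from every configuration, finite or infinite. Otherwise the run from the initial configuration is infinite, and after $j$ steps all stacks have length $O(\log^2(j+2))$.
\end{prop}
{\it Proof of Proposition~\ref{P3}.}
Represent $U$ by three stacks, holding its state and the two halves of its tape. The tape stacks end with markers that $U$ never removes or looks beneath. Let each step push the number of its rule on a fourth stack, so that steps can be undone. Let $\iota(w)$ be the initial contents of these four stacks, and let $T\leq\infty$ be the number of steps made from $\iota(w)$.

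The machine $\mathcal M_w$ also has a stack for its current instruction, a stack of return addresses, and stacks $Y_0,Y_1$ for tokens and separators $\#$. For $\{i,j\}=\{0,1\}$ it has the following procedure $P_i$.
\begin{enumerate}
\item Push $\#$ on $Y_j$, and push $\iota(w)$ on the stacks of $U$.
\item Until the top of $Y_i$ is $\#$, repeat: call $P_j$; make a step of $U$; move a token from $Y_i$ to $Y_j$.
\item Until the top of $Y_j$ is $\#$, repeat: pop a token from $Y_j$; call $P_j$; undo a step of $U$; push a token on $Y_i$.
\item Pop $\#$ from $Y_j$, pop $\iota(w)$, and return.
\end{enumerate}
The main program starts with $Y_0=\#$ and repeats for ever: push a token on $Y_0$; call $P_0$. The machine halts when an instruction cannot be carried out. In particular, $P_i$ may return only to a place where $P_i$ is called. Pushing or popping $\iota(w)$ is a single rule, so the number of rules does not depend on $w$.

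The \emph{budget} of a call of $P_i$ is the number $b\leq\infty$ of consecutive tokens on top of $Y_i$. Suppose that $b$ is finite, $b\leq T$, and these tokens lie on $\#$. Then the inner calls have budgets $0,\ldots,b-1,b-1,\ldots,0$, and by induction the call returns with all stacks restored. If $T<\infty$, any other call halts the machine within $T+1$ passes of loop 2.

Let $T=\infty$. Then the main program runs for ever. A call with budget $b$ takes at least $2^b$ steps. It has at most $b+1$ nested levels, each of which uses space $O(b+1)$. This gives the bound on the stacks.

Let $T<\infty$, and suppose that some configuration has an infinite run. Every call made during this run has budget at most $T$ and returns with the stacks restored. Budgets increase along the main loop and along loop 2, and decrease along loop 3. So the run never visits the main program, and loops 2 and 3 always end. Therefore the procedure in which the run begins returns, then its caller returns, and so on without end.

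Suppose that in this chain $P_j$ returns to $P_i$ with $b$ tokens on top of $Y_j$. Whichever loop $P_i$ resumes in, it goes on to make a call with budget at least $b-1$, if $b\geq1$. It then returns with at least $b+1$ tokens on top of $Y_i$. So the budgets are unbounded, which is a contradiction. Proposition~\ref{P3} is proved.

\end{document}
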